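\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\df}{def}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
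\newtheorem{corollary}{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\title[The local-global principle for traces]{The Local-Global Principle for Traces in Subgroups of the Modular Group: Finite Index Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the set of traces of an arbitrary subgroup of finite index in $\SL_2(\Z)$, not assumed to be a congruence subgroup. We prove that the number of integers up to $X$ which are traces modulo every integer, but are not traces, is $O(\exp((\log X)^{24/25}))$. In particular it is smaller than any power of $X$, so the polynomial families of exceptions found for Apollonian packings and for thin semigroups have no analogue here. The main new input is a polylogarithmic spectral gap for the Hecke correspondences of a noncongruence subgroup at almost all primes.
\end{abstract}

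\maketitle

\section{Introduction}

\subsection{Traces in subgroups of the modular group}
Let $\Delta$ be a subset of $\Gamma=\SL_2(\Z)$. An integer $t$ is \emph{admissible} for $\Delta$ if, for every $n\geq1$, it is congruent modulo $n$ to the trace of an element of $\Delta$. An admissible integer is \emph{exceptional} if it is not itself such a trace. The local-global principle predicts that a large enough group or semigroup has very few exceptional integers. Conjectures of this kind are formulated by Bourgain and Kontorovich for continued fraction semigroups \cite{BK18} and by Ogrodnik for the commutator subgroup of $\Gamma(2)$ \cite{Ogr}. For a subgroup of finite index, the problem is to determine the lengths of the closed geodesics on a finite cover of the modular surface. Lakeland \cite{Lak} constructs many such subgroups which have the same traces as $\Gamma$ up to sign.

More is known when the trace is replaced by a matrix entry. Bourgain and Kontorovich \cite{BK10} and Zhang \cite{Zha} bound the number of exceptions up to $X$ by $X^{1-\eta}$, with a small $\eta>0$, for thin groups of large critical exponent. A bound of this shape leaves room for whole polynomial families of exceptions. Such families do occur, as a result of reciprocity laws, for Apollonian packings \cite{HKRS} and for subsemigroups of $\Gamma$ \cite{RS}.

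In this paper we treat the traces of every subgroup of finite index, and show that the number of exceptions is $X^{o(1)}$. We do not prove that it is finite. The difficulty is that membership in a noncongruence subgroup cannot be detected locally. We compare the subgroup with its conjugates under Hecke correspondences at primes which split in $\Q(\sqrt{t^2-4})$. For some $t$ these primes may all be large, and so we need the resulting covers to mix quickly. The results are Theorems A, B and C below, and each is used to prove the next.

We first set up notation. Write $G=\SL_2(\R)$ and $u(x)=\sm1x01$, and let $\Gamma(n)$ be the principal congruence subgroup of level $n$. The entries of a matrix $\gamma$ are denoted $a,b,c,d$. For $r>0$ put $d_r=\diag(r^{-1/2},r^{1/2})$ and
$$
\gamma^{[r]}=d_r\gamma d_r^{-1}=\begin{pmatrix}a&b/r\\ rc&d\end{pmatrix}.
$$
If $\theta$ is a homomorphism on $\Gamma(W)$, its \emph{Hecke translate} is $\theta^{[r]}(\gamma)=\theta(\gamma^{[r]})$, defined whenever $\gamma^{[r]}\in\Gamma(W)$. The level $W$ is always a multiple of $6$. A prime $\ell$ is \emph{split for $t$} if $z^2-tz+1$ has two distinct roots modulo $\ell$.

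A homomorphism $\pi\colon\Gamma(W)\to C$ to a finite group is called \emph{purely noncongruence} if it kills every unipotent element of $\Gamma(W)$ and if $\pi(\Gamma(n))=C$ for every multiple $n$ of $W$. Any homomorphism from $\Gamma$ to a finite group restricts to a purely noncongruence homomorphism from $\Gamma(W)$ onto its image, once $W$ is divisible enough.

\subsection{Independence of Hecke translates}
The first result concerns the translates by the powers of one fixed integer.

\begin{thmx}\label{thmA}
Let $\pi\colon\Gamma(W)\to C$ be purely noncongruence. There is a squarefree integer $P$ prime to $W$ such that, for every $J\geq0$ and every multiple $n$ of $WP^J$, the map
$$
(\pi,\pi^{[P]},\dots,\pi^{[P^J]})\colon\Gamma(n)\to C^{J+1}
$$
is surjective.
\end{thmx}

This is a variant of Ihara's lemma, close to Serre's result on Hecke operators for noncongruence subgroups \cite{Tho}; compare also \cite[Prop.~2.5]{CD} for period homomorphisms. We need surjectivity on every congruence subgroup, and we give a short proof modelled on the computation of Mennicke symbols in \cite{BMS}.

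\subsection{Spectral gap}
For a lattice $\Lambda\subset G$, let $\lambda_1(\Lambda)$ be the bottom of the spectrum of the Laplacian on the functions of mean zero on $\Lambda\backslash\HH$.

\begin{thmx}\label{thmB}
Let $\pi\colon\Gamma(W)\to C$ be purely noncongruence and let $r\geq1$. For large $Y$ there is a set $\cB_Y$ of primes in $[Y,Y^2]$, with $\sum_{\ell\in\cB_Y}1/\ell\to0$ as $Y\to\infty$, which has the following property. If $n=\ell_1\cdots\ell_s$ is a product of $s\leq r$ distinct primes in $[Y,Y^2]\setminus\cB_Y$, then
$$
(\pi^{[\ell_1]},\dots,\pi^{[\ell_s]})\colon\Gamma(Wn)\to C^s
$$
is surjective, and its kernel $\Delta_n$ satisfies $\lambda_1(\Delta_n)\gg_{\pi,r}(\log Y)^{-14}$.
\end{thmx}

The theorem of Bourgain and Varj\'u \cite{BV} gives a uniform gap for the congruence subgroups of one fixed group, and this covers the case $s=1$. For $s\geq2$ the group $\Delta_n$ is cut out by several conjugates of $\ker\pi$ which move apart, and that theorem does not apply. Connectedness of the cover alone gives a gap which is a negative power of $Y$, and this is too weak for our purpose.

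\subsection{Local-global principle}
The following is our main result.

\begin{thmx}\label{thmC}
Let $\Delta\subset\Gamma$ be a subgroup of finite index and let $g\in\Gamma$. The number of integers $t$ with $|t|\leq X$ which are exceptional for the coset $g\Delta$ is
$$
O_\Delta\left(\exp\big((\log X)^{24/25}\big)\right).
$$
\end{thmx}

In particular, the exceptional set does not contain a positive proportion of the values of any nonconstant polynomial with integer coefficients.

\subsubsection{Applications to closed geodesics and periods}
Let $\overline\Delta=\bigcap_n\Delta\Gamma(n)$ be the congruence closure of $\Delta$. In the next statement closed geodesics need not be primitive, and lengths are counted without multiplicity.

\begin{corollary}
All but $O(\exp(L^{24/25}))$ of the lengths at most $L$ of closed geodesics on $\overline\Delta\backslash\HH$ are lengths of closed geodesics on $\Delta\backslash\HH$.
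\end{corollary}

\begin{proof}
Every trace of $\overline\Delta$ is admissible for $\Delta$, and a geodesic of length $L$ has trace $\pm2\cosh(L/2)$.
\end{proof}

The second application is to periods, for instance the suitably normalized periods of a newform of weight $2$ with rational coefficients. Their distribution modulo $m$ is known on average over denominators \cite{LS,CN}. Here we obtain information on the geodesics of a single length.

\begin{corollary}
Let $\psi\colon\Gamma_0(N)\to\Z$ be a surjective homomorphism, and let $m$ be prime to $6N\varphi(N)$. For all but $O(\exp((\log X)^{24/25}))$ of the traces $t$ of $\Gamma_0(N)$ with $|t|\leq X$, the values of $\psi$ on the elements of trace $t$ cover $\Z/m\Z$.
\end{corollary}

\begin{proof}
The closure of $\Gamma_0(N)$ in $\SL_2(\widehat\Z)$ has no quotient of prime order dividing $m$. Hence the kernel of $\psi$ modulo $m$ is dense in it, and every trace of $\Gamma_0(N)$ is admissible for every fibre of $\psi$ modulo $m$.
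\end{proof}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects facts about spectral gaps, lattice points and split primes. Theorem A is proved in Section~\ref{sec:indep}. In Section~\ref{sec:class} we let ideal class groups act on the closed geodesics of a given trace, and show that membership in a noncongruence subgroup cannot be almost invariant under many large primes. The reason is that such primes generate a subgroup of bounded index, which contains a bounded power of a small ideal, and invariance under that power contradicts Theorem A. In Section~\ref{sec:gap} we show that a small eigenvalue of $\Delta_n$ produces this kind of almost invariance, which proves Theorem B. Finally, in Section~\ref{sec:traces}, we use Theorem B to confine the exceptional integers to few residue classes modulo large primes, and deduce Theorem C by the argument of Gallagher's larger sieve \cite{Gal}.

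\section{Preliminaries}\label{sec:prelim}

\subsection{Spectral gaps}
All lattices in this paper are commensurable with $\Gamma$. Let $\|\cdot\|$ be the Euclidean norm on matrices, and put $\Omega=\{g\in G:\|g\|\leq8\}$. We write $\E$ for the average over $x\in\Lambda\backslash G$ and $g\in\Omega$, with respect to Haar probability measures. Averaging over $\Omega$ kills the functions orthogonal to $L^2(\Lambda\backslash\HH)$. On $L^2(\Lambda\backslash\HH)$ it acts as a function $h$ of the Laplacian with $1-h(\lambda)\asymp\min(\lambda,1)$. Since $\lambda_1(\Lambda)\leq1/4$, it follows that
\begin{equation}\label{eq:energy}
\inf_{\E f=0}\frac{\E|f(xg)-f(x)|^2}{\E|f(x)|^2}\asymp\lambda_1(\Lambda),
\end{equation}
with absolute constants. The number $\lambda_1(\Lambda)$ is unchanged by conjugation in $G$, and does not increase on passing to a subgroup of finite index.

We use two known results. By Selberg \cite{Sel}, congruence subgroups have $\lambda_1\geq3/16$. By Bourgain and Varj\'u \cite{BV}, if $\Delta\subset\Gamma$ is a fixed subgroup of finite index, the Cayley graphs of the groups $\Delta/(\Delta\cap\Gamma(n))$, $n\geq1$, with respect to fixed generators of $\Delta$ are expanders. By the comparison principle of Brooks (see \cite{Bro,BGS}), this means that $\lambda_1(\Delta\cap\Gamma(n))\gg_\Delta1$.

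Now let $\theta$ be a homomorphism from $\Gamma(W)$ to a finite group, and let $\ell$ be a prime dividing $n$. The kernel of $\theta^{[\ell]}$ on $\Gamma(Wn)$ contains $d_\ell^{-1}(\ker\theta\cap\Gamma(Wn\ell))d_\ell$. Therefore
\begin{equation}\label{eq:BV}
\lambda_1\big(\ker\theta^{[\ell]}\cap\Gamma(Wn)\big)\gg_\theta1 .
\end{equation}

\subsection{Lattice points}
We need the standard lattice point estimate, uniformly in the subgroup.

\begin{lem}\label{lem:count}
There is an absolute constant $c_0>0$ such that, for $\Lambda\subset\Gamma(6)$ of finite index, $\gamma_0\in\Gamma$ and $H\geq2$,
$$
\#\{\gamma\in\Lambda\gamma_0:\|\gamma\|\leq H\}=\frac{6H^2}{[\Gamma:\Lambda]}+O\big(H^{2-c_0\lambda_1(\Lambda)}\big).
$$
The implied constant is absolute.
\end{lem}

\begin{proof}
We are counting the points of $\Lambda\gamma_0i$ within distance $s$ of $i$, where $2\cosh s=H^2$. For $\rho$ less than an absolute constant, the discs of radius $\rho$ around $i$ and $\gamma_0i$ embed in $\Lambda\backslash\HH$. Let $f_1,f_2$ be their indicator functions, normalized to have integral $1$. Their $L^2$-norms are $O(1/\rho)$. The count lies between the two numbers $\langle K_{s\pm2\rho}f_1,f_2\rangle$, where $K_s$ is integration over discs of radius $s$.

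The surface has area $\pi[\Gamma:\Lambda]/6$, so the constant function contributes the main term with error $O(\rho H^2+1)$. By the decay of spherical functions, the rest of the spectrum contributes $O(\rho^{-2}H^{2-3c_0\lambda_1})$ for a suitable $c_0$. Take $\rho\asymp H^{-c_0\lambda_1}$.
\end{proof}

\subsection{Sections and their defects}
Let $\Lambda$ act on a finite set $A$. A \emph{section} is a measurable map $V\colon G\to A$ such that $V(\gamma x)=\gamma V(x)$ for all $\gamma\in\Lambda$ and $x\in G$. It may be prescribed freely on a fundamental domain. Its \emph{defect} $\df(V)$ is the probability that $V(xg)\neq V(x)$, for $x\in\Lambda\backslash G$ and $g\in\Omega$.

The defect does not change if $\Lambda$ is replaced by a subgroup of finite index, or if $V$ is replaced by a left translate. The defect of a pointwise function of several sections is at most the sum of their defects. Changing $V$ over a subset of $\Lambda\backslash G$ of measure $\varepsilon$ changes the defect by at most $2\varepsilon$.

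\begin{lem}\label{lem:const}
Let $\Lambda'$ be the kernel of the action of $\Lambda$ on $A$, and suppose that $\lambda_1(\Lambda')\geq\lambda>0$. A section $V$ is constant outside a subset of $\Lambda'\backslash G$ of measure $O_{\lambda,|A|}(\df(V))$. If $\df(V)$ is small enough in terms of $\lambda$ and $|A|$, this constant is fixed by $\Lambda$.
\end{lem}

\begin{proof}
By \eqref{eq:energy}, the indicator function of each fibre of $V$ has variance $O(\df(V))$. This gives the first claim. The second follows because $\Lambda$ permutes the fibres and preserves their measures.
\end{proof}

\subsection{Split primes}
The next lemma is a routine application of the large sieve, in the manner of Linnik.

\begin{lem}\label{lem:split}
Let $\exp((\log X)^{1/20})\leq Z\leq X$, and let $\cP$ be a set of primes in $[Z,2Z]$ with $|\cP|\gg Z/\log Z$. For all but $\exp(O((\log X)^{19/20}\log\log X))$ integers $t$ with $|t|\leq X$, at least $|\cP|/4$ primes of $\cP$ are split for $t$.
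\end{lem}

\begin{proof}
Put $m=\lceil4\log X/\log Z\rceil$. Apply the large sieve inequality \cite[Thm.~7.13]{IK} to the $m$-th power of $\sum_{\ell\in\cP}\chi(\ell)$, summing over primitive characters of conductor at most $X^2$. This gives
$$
\sum_\chi\Big|\sum_{\ell\in\cP}\chi(\ell)\Big|^{2m}\ll\big(X^4+(2Z)^m\big)\,m!\,|\cP|^m\ll(2Zm|\cP|)^m .
$$
So at most $O(\log X)^m$ characters have $|\sum_{\ell\in\cP}\chi(\ell)|\geq|\cP|/4$. For $|t|>2$, the character of $\Q(\sqrt{t^2-4})$ has conductor at most $X^2$. A given field arises from $O(\log X)$ values of $t$, because $t$ is the trace of a unit. Finally, only $O(\log X)$ primes divide $t^2-4$.
\end{proof}

\section{Hecke Translates at a Fixed Level}\label{sec:indep}

\subsection{Failure of translation invariance}

\begin{lem}\label{lem:mennicke}
Let $\theta\colon\Gamma(W)\to S$ be purely noncongruence, with $S\neq1$. There is a prime $p\nmid W$ such that the identity
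$$
\theta\big(u(W/p)\,\gamma\,u(-W/p)\big)=\theta(\gamma)
$$
holds on no congruence subgroup.
\end{lem}

\begin{proof}
Suppose that for every $p\nmid W$ the identity holds on some congruence subgroup. Fix $p$. Consider the elements $g\in\SL_2(\Q)$ such that $\gamma\mapsto\theta(g\gamma g^{-1})$ is $S$-conjugate to $\theta$ on some congruence subgroup. They form a group, which contains $\Gamma(W)$ and $u(W/p)$. These generate a dense subgroup of $\SL_2(\Q_p)$, since $\SL_2(\Z_p)$ is a maximal subgroup. Hence they generate the kernel of $\SL_2(\Z[1/p])\to\SL_2(\Z/W\Z)$. This kernel contains $d_r$ for $r=p^{2\varphi(W)}$.

Thus $\theta^{[r]}$ and some conjugate $s\theta s^{-1}$ agree on some $\Gamma(n)$. Both are defined on $\Lambda=\{\gamma\in\Gamma(W):r\mid b\}$. The subgroup $\Gamma(n)$ is normal in $\Lambda$ and maps onto $S$. It follows that
$$
\theta^{[r]}(\gamma)=z(\gamma)\,s\theta(\gamma)s^{-1}\qquad(\gamma\in\Lambda),
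$$
where $z$ is a homomorphism from $\Lambda/\Gamma(n)$ to the centre of $S$. It kills the upper and lower triangular unipotent elements of $\Lambda$.

Extend $z$ to the closure of $\Lambda$ in $\SL_2(\widehat\Z)$, which is a product of local groups. At a prime not dividing $Wp$, the local group is generated by the two unipotent subgroups. At a prime dividing $Wp$, each element is a product of a lower unipotent element, $\diag(a,a^{-1})$, and an upper unipotent element. So $z(\gamma)$ depends only on $a$. Iterating the displayed identity $|S|$ times, we obtain
\begin{equation}\label{eq:periodic}
\theta(\gamma^{[p^e]})=\theta(\gamma)\quad\text{for $\gamma\in\Gamma(W)$ with $p^e\mid b$,}\qquad e=2\varphi(W)|S| .
\end{equation}

Since $\theta$ kills unipotent elements, $\theta(\gamma)$ is a function $F(a,c)$ of the first column of $\gamma$, and
$$
F(a,c)=F(a+Wc,c)=F(a,c+Wa).
$$
If $p\nmid aW$, we can complete $(a,c)$ to an element of $\Gamma(W)$ with $p^e\mid b$. By \eqref{eq:periodic}, it follows that $F(a,m^ec)=F(a,c)$ for every positive $m$ prime to $aW$.

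Now take $\gamma\in\Gamma(eW^2)$ with $c\neq0$. By Dirichlet's theorem there is a prime $q\equiv-a\pmod{Wc}$. Then $q\equiv-1\pmod{eW^2}$, so $\F_q^\times$ is generated by $-1$ and the $e$-th powers. Choose a positive $m$ prime to $qW$ with $m^ec\equiv\pm W\pmod{qW}$. We find
$$
F(a,c)=F(-q,c)=F(-q,m^ec)=F(-q,\pm W)=F(1,\pm W)=1 .
$$
The elements of $\Gamma(eW^2)$ with $c=0$ are unipotent. So $\theta$ is trivial on $\Gamma(eW^2)$, a contradiction.
\end{proof}

\subsection{Proof of Theorem A}
For each simple quotient $\theta\colon C\to S$, apply Lemma~\ref{lem:mennicke} to $\theta\circ\pi$. Let $P$ be the product of the distinct primes obtained. We argue by induction on $J$, the case $J=0$ being the hypothesis on $\pi$.

The first $J$ coordinates map $\Gamma(n)$ onto $C^J$. The last maps it onto $C$, because $\Gamma(n)^{[P^J]}$ contains $\Gamma(nP^J)$. Suppose that the whole map is not onto. By Goursat's lemma, there are a simple quotient $\theta\colon C\to S$ and a homomorphism $\theta'\colon C^J\to S$ such that
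$$
\theta\circ\pi^{[P^J]}=\theta'\circ(\pi,\dots,\pi^{[P^{J-1}]})\quad\text{on }\Gamma(n).
$$
Let $p\mid P$ be the prime attached to $\theta$, and put $\beta=u(WP^J/p)$. For $i<J$, the map $\pi^{[P^i]}$ is defined and trivial at $\beta$. So the right-hand side is invariant under conjugation by $\beta$, and hence so is the left-hand side. As $\beta^{[P^J]}=u(W/p)$, this contradicts the choice of $p$. \qed

\section{The Action of Class Groups on Closed Geodesics}\label{sec:class}

In this section $A\geq5$ is a fixed constant, $Y\to\infty$, and $T=Y^A$.

\subsection{Geodesics of a given trace}\label{subsec:packets}
For $|t|>2$, let $\cX_t$ be the set of $\Gamma$-conjugacy classes of elements of $\Gamma(W)$ of trace $t$. Let $\cX$ be the union of the $\cX_t$ with $2<|t|\leq T$. Each class has a representative with entries $O(|t|)$, so the divisor bound gives $|\cX_t|\leq T^{1+o(1)}$.

We use the Chebotarev theorem for closed geodesics \cite{Sar} in the following form. One has $|\cX|\asymp T^2/\log T$. Moreover, fix a conjugation-invariant subset of $\Gamma(W)$ which is a union of cosets of a subgroup of finite index, and let $\kappa$ be its density in $\Gamma(W)$. Then it contains $(\kappa+o(1))|\cX|$ of the classes in $\cX$.

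Put $\cO_t=\Z[z]/(z^2-tz+1)$. A conjugacy class of trace $t$ is the same as an isomorphism class of oriented lattices of rank two with an action of $\cO_t$. It lies in $\Gamma(W)$ if and only if $(z-1)/W$ acts on the lattice. So the narrow class group $\Pic^+(\cO_t)$ acts on $\cX_t$ by multiplication. We write $h_t$ for its order.

A prime $\ell$ which is split for $t$ factors in $\cO_t$ as $\fl\bar\fl$, and $\bar\fl$ acts as the inverse of $\fl$. Any $x\in\cX_t$ has a representative $\gamma$ with $\ell\mid b$, $\ell\mid c$ and $\fl=(\ell,z-a)$. Then $\fl x$ is the class of $\gamma^{[\ell]}$, and $\bar\fl x$ is the class of $\gamma^{[1/\ell]}$. Similarly, let $P$ be a product of distinct split primes and let $\fp$ be an ideal of norm $P$. For any $M\geq1$ we can choose $\gamma$ with $P^M\mid b$ and $\fp=(P,z-a)$, and then $\fp^ix$ is the class of $\gamma^{[P^i]}$ for $0\leq i\leq M$.

\subsection{Ideals without small prime factors}

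\begin{lem}\label{lem:sieve}
There is an integer $k=k(A)$ with the following property. Let $2<|t|\leq T$ and fix a class in $\Pic^+(\cO_t)$. Then $\sum1/N\fa\ll_A1/h_t$, where the sum is over the ideals $\fa$ in this class whose norm lies in $[Y^k,Y^{2k}]$ and has no prime factor less than $Y$.
\end{lem}

\begin{proof}
Put $D=t^2-4$, let $\chi$ be the Kronecker symbol of $D$, and let $\epsilon\leq T$ be the fundamental totally positive unit of $\cO_t$. The ideals in the class with norm at most $N$ correspond to the integer points in a sector of the region $0<Q\leq N$. Here $Q$ is a reduced primitive binary form of discriminant $D$, whose value is the norm. The sector has area $N\log\epsilon/\sqrt D$ and perimeter $T^{O(1)}\sqrt N$. For every prime $p$, the proportion of residue classes on which $p\nmid Q$ is $(1-1/p)(1-\chi(p)/p)$.

Apply an upper bound sieve of dimension two and level $Y^{O(1)}$ \cite[Ch.~6]{IK}. If $N\geq Y^k$ and $k$ is large, the number of these ideals whose norm has no prime factor less than $Y$ is
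$$
\ll\frac{N\log\epsilon}{\sqrt D\,\log Y}\prod_{p<Y}\Big(1-\frac{\chi(p)}p\Big).
$$
Sum over dyadic ranges and use the class number formula $h_t\log\epsilon=\sqrt D\,L(1,\chi)$. The sum in the lemma is then $\ll_Ah_t^{-1}L(1,\chi)\prod_{p<Y}(1-\chi(p)/p)$.

It remains to bound $L(1,\chi)$. The function $1*\chi$ is nonnegative, and its sum up to $y$ is $yL(1,\chi)+O(D\sqrt y)$. Since $L(1,\chi)\gg D^{-1/2}$, the main term dominates for $y\geq T^8$. Hence
$$
L(1,\chi)\log T\ll\sum_{n\leq T^{16}}\frac{(1*\chi)(n)}n\leq\prod_{p\leq T^{16}}\Big(1-\frac1p\Big)^{-1}\Big(1-\frac{\chi(p)}p\Big)^{-1}.
$$
By Mertens' theorem, the right-hand side is $\ll_A\log T\prod_{p<Y}(1-\chi(p)/p)^{-1}$.
\end{proof}

\subsection{Almost invariance under large primes}
Let $N_1,N_2$ be normal subgroups of finite index in $\Gamma$, and suppose that $N_1$ is not a congruence subgroup. Take $W$ such that the map $\pi_1$ from $\Gamma(W)$ onto its image $C_1$ in $\Gamma/N_1$ is purely noncongruence. Then $C_1\neq1$. Let $f_i$ be the indicator function of $N_i$, regarded as a function on $\cX$.

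\begin{prop}\label{prop:class}
For each $Y$, let $\cL$ be a set of primes in $[Y,Y^2]$. Suppose that, uniformly for $\ell\in\cL$, there are $O(T^2/\log^2T)$ classes $x\in\cX$ such that $\ell$ is split for the trace of $x$ and $f_1(\fl x)\neq f_2(\bar\fl x)$ for some $\fl\mid\ell$. Then $\sum_{\ell\in\cL}1/\ell\to0$.
\end{prop}

\begin{proof}
Suppose that $\sum_{\ell\in\cL}1/\ell\geq\sigma>0$ along a sequence $Y\to\infty$. Give each trace $t$ the weight $|\cX_t|/|\cX|$. By \emph{most $t$} we mean all $t$ outside a set of weight $o(1)$.

For $\fa\in\Pic^+(\cO_t)$, let $e_t(\fa)$ be the proportion of $x\in\cX_t$ with $f_1(\fa^4x)\neq f_1(x)$. Then $e_t(\fa^{-1})=e_t(\fa)$ and $e_t(\fa\fa')\leq e_t(\fa)+e_t(\fa')$. Unless $\fl x$ or $\fl^3x$ is one of the classes counted in the hypothesis, we have $f_1(x)=f_2(\fl^2x)=f_1(\fl^4x)$. Thus, for each $\ell\in\cL$, the weighted sum of $e_t(\fl)$ over the $t$ for which $\ell$ splits is $O(1/\log T)$.

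Next, the Legendre symbol of $t^2-4$ has mean $-1/\ell$ over $t$ modulo $\ell$. Expanding the square and using the Chinese remainder theorem gives
$$
\sum_{|t|\leq T}\Big|\sum_{\ell\in\cL}\frac1\ell\Big(\frac{t^2-4}\ell\Big)\Big|^2\ll\frac TY+Y^4\ll\frac TY .
$$
A set of $O(T/Y)$ traces has weight $o(1)$, and $O(1)$ primes of $\cL$ divide $t^2-4$. So for most $t$, the primes of $\cL$ which are split for $t$ have $\sum1/\ell\geq\sigma/3$. Combining this with Markov's inequality, we find for most $t$ a set $\cL_t$ of split prime ideals, with distinct norms in $[Y,Y^2]$, such that
$$
\sum_{\fl\in\cL_t}\frac1{N\fl}\geq\frac\sigma4\qquad\text{and}\qquad e_t(\fl)\leq(\log T)^{-1/2}\quad(\fl\in\cL_t).
$$

Let $k$ be as in Lemma~\ref{lem:sieve}. The products $\fa$ of $k$ elements of $\cL_t$ have $\sum1/N\fa\geq(\sigma/4)^k/k!$. By that lemma, the set $E_t$ of their classes has at least $h_t/K$ elements, for an integer $K$ depending only on $\sigma$ and $A$. On $E_tE_t^{-1}$ we have $e_t\leq2k(\log T)^{-1/2}$.

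Let $P$ be given by Theorem A for $\pi_1$. Let $\cX'\subset\cX$ consist of the classes for whose trace all prime factors of $P$ are split. These primes are at least $5$ and do not divide $W$, so $\cX'$ has positive density in $\cX$. For such a trace, choose an ideal $\fp$ of norm $P$. Two of the sets $\fp^jE_t$ with $0\leq j\leq K$ must meet, so $\fp^j\in E_tE_t^{-1}$ for some $1\leq j\leq K$. Put $m=4\cdot K!$. For every fixed $J$, it follows that
\begin{equation}\label{eq:constant}
f_1(x)=f_1(\fp^mx)=\dots=f_1(\fp^{mJ}x)
\end{equation}
for all but $o(|\cX|)$ classes $x\in\cX'$.

We now compute the density of \eqref{eq:constant} directly. Fix the residue class of $\gamma\in\Gamma(W)$ modulo $WP^{mJ}$, and one of the at most $P$ choices for $\fp$. After conjugating by a fixed element of $\Gamma$, we may assume that $\fp^ix$ is the class of $\gamma^{[P^i]}$ for $i\leq mJ$. By Theorem A, the elements $\pi_1^{[P^i]}(\gamma)$ are independent and uniformly distributed in $C_1$ as $\gamma$ runs over the residue class. By the Chebotarev theorem, the classes of $\cX'$ which satisfy \eqref{eq:constant} for some $\fp$ have density at most $2P(1-1/|C_1|)^{J+1}$ in $\cX$. For large $J$ this is less than the density of $\cX'$, a contradiction.
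\end{proof}

\section{The Spectral Gap at Almost All Primes}\label{sec:gap}

Let $\pi\colon\Gamma(W)\to C$ and $r$ be as in Theorem B. Implied constants in this section may depend on them. Let $P$ be given by Theorem A for $\pi$. For a prime $\ell\in[Y,Y^2]$, put
$$
\Lambda_\ell=\{\gamma\in\Gamma(WP):\ell\mid b,\ \ell\mid c\}.
$$
We call $\ell$ \emph{bad} if there exist
\begin{itemize}
\item a simple quotient $S$ of $C$,
\item homomorphisms $\theta_1,\theta_2\colon\Gamma(WP)\to S$ such that $\ker\theta_1$ is not a congruence subgroup, and
\item a section $V\colon G\to S$ with $\df(V)\leq(\log Y)^{-7}$ which satisfies
\begin{equation}\label{eq:bad}
V(\gamma x)=\theta_2^{[1/\ell]}(\gamma)\,V(x)\,\theta_1^{[\ell]}(\gamma)^{-1}
\end{equation}
for all $\gamma\in\Lambda_\ell$.
\end{itemize}
Let $\cB_Y$ be the set of bad primes. Theorem B is the combination of Propositions~\ref{prop:rare} and~\ref{prop:good} below.

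\subsection{Bad primes are rare}

\begin{prop}\label{prop:rare}
One has $\sum_{\ell\in\cB_Y}1/\ell\to0$.
\end{prop}

\begin{proof}
There are finitely many triples $(S,\theta_1,\theta_2)$, so we may fix one. Let $N_i$ be the intersection of the $\Gamma$-conjugates of $\ker\theta_i$. We verify the hypothesis of Proposition~\ref{prop:class}, taking the level there to be a multiple of $WP$. We choose $A\geq5$ with $3c_0A/16\geq4$. Put $R=\log^2T$.

\emph{Step 1: choice of representatives.} Suppose that $f_1(\fl x)\neq f_2(\bar\fl x)$. Represent $x$ by $\gamma\in\Lambda_\ell$ as in Section~\ref{subsec:packets}. Assume first that $\gamma^{[\ell]}\in N_1$ and $\gamma^{[1/\ell]}\notin N_2$. Then $\theta_2(\alpha\gamma^{[1/\ell]}\alpha^{-1})\neq1$ for some $\alpha\in\Gamma$. This condition depends only on $\alpha$ modulo $WP$, so we may take $\alpha\in\Gamma(\ell^2)$. After conjugating $\gamma$ by $\alpha^{[\ell]}$, we have $\theta_1^{[\ell]}(\gamma)=1$ and $\theta_2^{[1/\ell]}(\gamma)\neq1$. The other case is symmetric. In both cases, \eqref{eq:bad} shows that $x$ has a representative $\gamma\in\Lambda_\ell$ with
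\begin{equation}\label{eq:holonomy}
V(\gamma y)\neq V(y)\quad\text{for all }y\in G.
\end{equation}

\emph{Step 2: geodesics high in the cusp.} Suppose that the geodesic of $x$ reaches a height greater than $R$ on the modular surface. Then $x$ has a representative with $0<|c|\leq T/R$ and $0\leq a<|c|$. Given $a$ and $c$, its trace is determined modulo $c$. So there are $O(T^2/R)$ such classes, which is acceptable. Let $\cG$ contain one representative satisfying \eqref{eq:holonomy} for each remaining class.

\emph{Step 3: each geodesic contributes to the defect.} Put $B=\{g\in G:\|g\|\leq2\}$, so that $B^{-1}BB\subset\Omega$. Let $\phi(y)$ be the probability that $V(yg)\neq V(y)$ for $g\in\Omega$. For $\gamma\in\cG$, choose $x_0\in G$ with $\gamma x_0=\pm x_0d_{e^L}$, where $1<L\leq2\log T$. Put $m=\lceil L\rceil$, $x_i=x_0d_{e^i}$ for $i<m$, and $x_m=\gamma x_0$. Then $x_i^{-1}x_{i+1}\in B$.

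Choose $b_0,\dots,b_{m-1}\in B$ independently and uniformly, and put $b_m=b_0$. By \eqref{eq:holonomy}, $V(x_ib_i)\neq V(x_{i+1}b_{i+1})$ for some $i$. Taking expectations gives
$$
1\ll\sum_{i<m}\int_B\phi(x_ib)\,db .
$$
Sum over $\gamma$ and unfold, with respect to a fixed Haar measure on $G$. We obtain
\begin{equation}\label{eq:unfold}
|\cG|\ll\int_{\Lambda_\ell\backslash G}\phi(y)\mu(y)\,dy,
\end{equation}
where $\mu(y)$ is the number of triples $(\gamma,i,\beta)$ with $\beta\in\Lambda_\ell$ and $\beta y\in x_iB$.

\emph{Step 4: the geodesics are spread out.} To such a triple attach $\gamma'=\beta^{-1}\gamma\beta\in\Lambda_\ell$. It determines $\gamma$. There are $O(\log T)$ choices for $i$, and then $O(1)$ choices for $\beta$, because hyperbolic elements of $\Gamma$ have translation length greater than $1$. Moreover $\|y^{-1}\gamma'y\|\ll T$. If $\mu(y)\neq0$, Step 2 lets us write $y=\alpha y_0$ with $\alpha\in\Gamma$ and $\|y_0\|^2\ll R$. So $\|\alpha^{-1}\gamma'\alpha\|\ll RT$.

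The group $\alpha^{-1}\Lambda_\ell\alpha$ is a congruence subgroup of index $O(Y^4)$. By Lemma~\ref{lem:count} and the choice of $A$,
$$
\mu(y)\ll\frac{R^2T^2\log T}{[\Gamma:\Lambda_\ell]} .
$$
The integral of $\phi$ is $O(\df(V)[\Gamma:\Lambda_\ell])$. Hence \eqref{eq:unfold} gives
$$
|\cG|\ll\df(V)\,T^2\log^5T\ll T^2/\log^2T,
$$
as required.
\end{proof}

\subsection{Small eigenvalues come from bad primes}

\begin{prop}\label{prop:good}
Let $n=\ell_1\cdots\ell_s$ be a product of $s\leq r$ distinct primes in $[Y,Y^2]$, none of them bad. Then $\xi=(\pi^{[\ell_i]})_i\colon\Gamma(Wn)\to C^s$ is surjective, and $\lambda_1(\ker\xi)\gg(\log Y)^{-14}$.
\end{prop}

\begin{proof}
Let $\Gamma(Wn)$ act through $\xi$ on the space of real functions on $C^s$ with sum zero. Let $f$ be an equivariant map from $G$ to this space with
$$
\E\|f(x)\|^2=1,\qquad\E\|f(xg)-f(x)\|^2\leq\varepsilon^2 .
$$
If $\xi$ is not onto, there is such an $f$ with $\varepsilon=0$. If $\xi$ is onto and $\lambda_1(\ker\xi)$ is small, then by \eqref{eq:energy} and Selberg's bound there is one with $\varepsilon^2\ll\lambda_1(\ker\xi)$. So it suffices to show that some $\ell_i$ is bad when $\varepsilon$ is at most a small constant times $(\log Y)^{-7}$.

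\emph{Step 1: rounding.} The invariant function $\|f\|$ has variance $O(\varepsilon^2)$ by \eqref{eq:energy}. So $\|f\|\geq1/2$ outside a set of measure $O(\varepsilon^2)$. Let $f'=f/\|f\|$, extended equivariantly by unit vectors where $f=0$. Then $\E\|f'(xg)-f'(x)\|\ll\varepsilon$.

A unit vector with sum zero has a negative coordinate, and a coordinate at least $c_1$, for some $c_1\gg1$. For $0<\tau<c_1$, the set $A_\tau(x)$ of coordinates where $f'(x)\geq\tau$ is therefore a nonempty proper subset of $C^s$. Averaging over $\tau$, we find a section $A_\tau$ of defect $O(\varepsilon)$. By Lemma~\ref{lem:const}, the $C^s$-orbit of $A_\tau(x)$ is constant outside a set of measure $O(\varepsilon)$. Modifying $A_\tau$ on that set gives a section $G\to C^s/H$ of defect $O(\varepsilon)$, where $H$ is a proper subgroup of $C^s$.

\emph{Step 2: isolating one prime.} Let $I$ be a minimal set of indices such that $H$ does not project onto $C^I$. If $|I|=1$, then Lemma~\ref{lem:const} and \eqref{eq:BV} give a fixed point of $C$ on a nontrivial coset space, which is impossible. So $|I|\geq2$. Pick $i\in I$ and write $\ell=\ell_i$.

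By Goursat's lemma, there are a simple quotient $\theta\colon C\to S$ and a homomorphism $\theta'\colon C^{I\setminus\{i\}}\to S$ which agree on $H$. Put $\theta_1=\theta\circ\pi$ and $\eta=\theta'\circ(\pi^{[\ell_j]})_{j\in I\setminus\{i\}}$. We obtain $U\colon G\to S$ of defect $O(\varepsilon)$ with
$$
U(\gamma x)=\theta_1^{[\ell]}(\gamma)\,U(x)\,\eta(\gamma)^{-1}\qquad(\gamma\in\Gamma(Wn)).
$$
The homomorphism $\eta$ is defined on all of $\Gamma(Wn/\ell)$. Choose $\beta$ in this group with upper left entry divisible by $\ell$. Then $\beta'=d_\ell\beta d_\ell$ lies in $\Gamma$, and $(\beta\gamma\beta^{-1})^{[\ell]}=\beta'\gamma^{[1/\ell]}\beta'^{-1}$. Put
$$
\theta_2(\gamma)=\theta_1(\beta'\gamma\beta'^{-1}),\qquad V(x)=U(\beta x)\,\eta(\beta)\,U(x)^{-1}.
$$
Then $V$ has defect $O(\varepsilon)$ and satisfies \eqref{eq:bad} for $\gamma\in\Gamma(Wn)$.

\emph{Step 3: lowering the level.} The homomorphisms $\xi_1=\theta_1^{[\ell]}$ and $\xi_2=\theta_2^{[1/\ell]}$ are defined on $\Lambda=\{\gamma\in\Gamma(W):\ell\mid b,\ \ell\mid c\}$. For $\alpha\in\Lambda$, put
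$$
V_\alpha(x)=\xi_2(\alpha)^{-1}V(\alpha x)\xi_1(\alpha).
$$
This has the same transformation law under $\Gamma(Wn)$ and the same defect as $V$. It depends only on $\alpha\Gamma(Wn)$, and $(V_\alpha)_{\alpha'}=V_{\alpha\alpha'}$.

The map $V^{-1}V_\alpha$ is a section for the action of $\Gamma(Wn)$ on $S$ by conjugation through $\xi_1$. By Lemma~\ref{lem:const} and \eqref{eq:BV}, it equals a central element $z(\alpha)\in S$ outside a set of measure $O(\varepsilon)$. Since $\varepsilon$ is small, $z$ is a homomorphism on $\Lambda/\Gamma(Wn)$. Thus, for each $\alpha\in\Lambda$, the identity
\begin{equation}\label{eq:twisted}
V(\alpha x)=z(\alpha)\,\xi_2(\alpha)V(x)\xi_1(\alpha)^{-1}
\end{equation}
holds outside a set of measure $O(\varepsilon)$.

Fix a fundamental domain $\mathcal F$ for $\Lambda$. For a coset representative $\alpha_0$ of $\Gamma(Wn)$ in $\Lambda$, restrict $V$ to $\alpha_0\mathcal F$ and extend it to $G$ by \eqref{eq:twisted}. On average over $\alpha_0$, this changes $V$ on a set of measure $O(\varepsilon)$. We may therefore assume that \eqref{eq:twisted} holds exactly, and still $\df(V)\ll\varepsilon$.

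\emph{Step 4: removing the twist.} If $S$ is nonabelian, then $z=1$. Restricting $\theta_1$ and $\theta_2$ to $\Gamma(WP)$ shows that $\ell$ is bad.

Suppose that $S$ is abelian, and write it additively. We have $\Lambda/\Gamma(Wn)\cong\F_\ell^\times\times\SL_2(\Z/(n/\ell)\Z)$, and the second factor is perfect. So $z(\gamma)$ depends only on $a$ modulo $\ell$. In particular $z(\gamma^{[P]})=z(\gamma)$ for $\gamma\in\Lambda_\ell$. It follows that $x\mapsto V(d_Px)-V(x)$ satisfies \eqref{eq:bad} on $\Lambda_\ell$, with each $\theta_j$ replaced by $\theta_j^{[P]}-\theta_j$. Its defect is $O(\varepsilon)$. By Theorem A, the homomorphism $\theta_1^{[P]}-\theta_1$ is nonzero on every congruence subgroup. So $\ell$ is bad in this case too.
\end{proof}

\section{The Local-Global Principle for Traces}\label{sec:traces}

We now prove Theorem C. The coset $g\Delta$ is a finite union of cosets of the normal core of $\Delta$, and an integer admissible for the union is admissible for one of them. So we may assume that $\Delta$ is normal. Let $\pi\colon\Gamma\to\Gamma/\Delta$ be the quotient map, and choose $W$ such that $\pi\colon\Gamma(W)\to C=\pi(\Gamma(W))$ is purely noncongruence. Implied constants may depend on $\Delta$.

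\subsection{Matrices with a prescribed trace}
Let $t$ be admissible for $g\Delta$, and put $\Z_W=\prod_{p\mid W}\Z_p$. By compactness there is $h=\sm{a_h}{b_h}{c_h}{d_h}\in\SL_2(\Z_W)$ of trace $t$ which is congruent modulo $W$ to an element of $g\Delta$.

We can arrange that $c_h$ divides $W$, as follows. Let $p^e\parallel W$, and suppose that $p^e\mid c_h$. If $p^e\nmid b_h$, conjugate the $p$-component of $h$ by $\sm0{-1}10$. If $p^e\mid b_h$, replace $(b_h,c_h)$ by $(b_hc_h/p^e,p^e)$ in that component. After these changes, $h$ is congruent modulo $W$ to a $\Gamma$-conjugate $h_0$ of an element of $g\Delta$. Write $c_h=c_*w$, where $c_*$ is a positive divisor of $W$ and $w\in\Z_W^\times$.

Every primitive integer vector $v\equiv(a_h,c_h)\pmod W$ is the first column of some $\gamma\in\Gamma$ with $\gamma\equiv h_0\pmod W$. Put
$$
F(v)=\pi(\gamma h_0^{-1})\in C .
$$
This is well defined because $\pi$ kills $u(W)$. It satisfies $F(\delta v)=\pi(\delta)F(v)$ for $\delta\in\Gamma(W)$.

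\begin{lem}\label{lem:local}
Suppose that $t$ is exceptional. Let $a$ and $m>0$ be integers with
$$
a\equiv a_h\pmod{W^2},\qquad m\equiv w\pmod W,\qquad a^2-ta+1\equiv0\pmod m .
$$
Then $F(a,c_*m)\neq1$.
\end{lem}

\begin{proof}
We have $a(t-a)-1\equiv b_hc_h\pmod{W^2}$. Hence $b=(a(t-a)-1)/(c_*m)$ is an integer, congruent to $b_h$ modulo $W$. The matrix $\gamma=\sm ab{c_*m}{t-a}$ lies in $\Gamma$, has trace $t$, and is congruent to $h_0$ modulo $W$. If $F(a,c_*m)=1$, then $\gamma\in h_0\Delta$, and a conjugate of $\gamma$ lies in $g\Delta$.
\end{proof}

\subsection{Choice of auxiliary primes}
Let $X$ be large, and put
$$
Y=\exp\big((\log X)^{1/20}\big),\qquad H=\exp\big((\log X)^{19/20}\big),\qquad k=\lfloor(\log X)^{1/2}\rfloor .
$$
Apply Theorem B with $r=16$. The primes in $[Y,Y^2]\setminus\cB_Y$ have $\sum1/\ell\gg1$. So there is a set $\cP$ of such primes which lies in one interval $[Z,2Z]$ and one class $\ell_0$ modulo $W$, with $|\cP|\gg Z/\log Z$.

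Apply Lemma~\ref{lem:split} to $\cP$, and to the primes of $[H,2H]$ in each invertible class modulo $W$. We discard the integers $t$ which it excludes. Their number is within the bound of Theorem C.

To each remaining exceptional $t$ with $|t|\leq X$ attach the following data:
\begin{itemize}
\item the class of $h_0$ modulo $\Delta\cap\Gamma(W)$, the divisor $c_*$, and the residues of $a_h$ modulo $W^2$ and of $w$ modulo $W$;
\item $k$ distinct primes $\ell_1,\dots,\ell_k\in\cP$ which are split for $t$, and a root $\rho_i$ of $z^2-tz+1$ modulo each $\ell_i$.
\end{itemize}
There are $O(Y^{4k})=O(H)$ possibilities for these data. Fix them, and let $\cE$ be the corresponding set of exceptional integers. It suffices to prove that $|\cE|\ll H$.

\subsection{A moment estimate}
Let $\cV$ be the set of primitive vectors $v=(a,c)$ with $(a,\ell_0c)\equiv(a_h,c_h)\pmod W$. For $v\in\cV$ with $\ell_i\nmid c$, choose $j$ with $a+W^2jc\equiv\rho_i\pmod{\ell_i}$, and put
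$$
v_i=(a+W^2jc,\ \ell_ic),\qquad\chi_i(v)=\mathbf 1_{F(v_i)=1}-\frac1{|C|}.
$$
The vector $v_i$ is primitive, and $F(v_i)$ does not depend on the choice of $j$. Put $\chi_i(v)=0$ if $\ell_i\mid c$.

\begin{prop}\label{prop:moment}
The number of $v\in\cV$ with $\|v\|\leq3W^2H$ such that $\chi_i(v)=-1/|C|$ for all $i$ is $O(H^2/(\log X)^4)$.
\end{prop}

\begin{proof}
Each such $v$ is the first column $v(\gamma)$ of some $\gamma\in\Gamma$ with $\|\gamma\|\leq H'=6W^2H$. So the number in question is at most
\begin{equation}\label{eq:moment}
\Big(\frac{|C|}k\Big)^{16}\sum_{\|\gamma\|\leq H',\ v(\gamma)\in\cV}\Big(\sum_{i=1}^k\chi_i(v(\gamma))\Big)^{16}.
\end{equation}
Expand the sixteenth power. There are $O(k^8)$ terms in which no index occurs exactly once, and each contributes $O(H^2)$ to the sum over $\gamma$.

Consider a term in which some index occurs exactly once. Let $I$ be its set of indices, and put $n=\prod_{i\in I}\ell_i$. Split the sum into cosets $\Gamma(Wn)\gamma_1$, and write $v=v(\gamma_1)=(a,c)$. If $c$ is not prime to $n$, the term vanishes on this coset. Otherwise a single integer $j$ serves for all $i\in I$ and all elements of the coset. With $\beta=u(W^2j)$, we have
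$$
F\big((\delta v)_i\big)=\pi^{[\ell_i]}(\beta\delta\beta^{-1})\,F(v_i)\qquad(\delta\in\Gamma(Wn),\ i\in I).
$$
So the term is constant on cosets of $\beta^{-1}\Delta_n\beta$. By the surjectivity in Theorem B, its sum over these cosets is zero.

Now count the points in each coset by Lemma~\ref{lem:count}. The main terms cancel. Since $[\Gamma:\Delta_n]\ll Y^{96}$ and $\lambda_1(\Delta_n)\gg(\log X)^{-14/20}$, the term contributes
$$
\ll Y^{96}H^{2-c_0\lambda_1(\Delta_n)}\ll H^2\exp\big(-(\log X)^{1/5}\big).
$$
Hence \eqref{eq:moment} is $O(H^2k^{-8})$.
\end{proof}

\subsection{Proof of Theorem C}
Let $\cQ$ be the set of primes $q\in[H,2H]$ with $\ell_0q\equiv w\pmod W$. Then $|\cQ|\gg H/\log X$. For $q\in\cQ$, let $\cE_q$ be the set of $t\in\cE$ for which $q$ is split, and let $\nu(q)$ be the number of residue classes modulo $q$ which meet $\cE_q$. Because of the integers we discarded,
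\begin{equation}\label{eq:many}
\sum_{q\in\cQ}|\cE_q|\geq\frac{|\cE||\cQ|}4 .
\end{equation}

Given $t\in\cE_q$, choose $a\in[1,W^2q]$ with $a\equiv a_h\pmod{W^2}$ and $a^2-ta+1\equiv0\pmod q$. Then $v=(a,c_*q)$ lies in $\cV$ and has norm at most $3W^2H$. Applying Lemma~\ref{lem:local} to $v_i$, with $m=\ell_iq$, shows that $\chi_i(v)=-1/|C|$ for all $i$. The vector $v$ determines $q$ and the class of $t$ modulo $q$. So Proposition~\ref{prop:moment} gives
\begin{equation}\label{eq:few}
\sum_{q\in\cQ}\nu(q)\ll\frac{H^2}{(\log X)^4}.
\end{equation}

Let $M$ be the number of triples $(q,t,t')$ with $t,t'\in\cE_q$ and $t\equiv t'\pmod q$. A nonzero difference $t-t'$ has $O(\log X)$ prime factors, so $M\ll|\cE|H+|\cE|^2\log X$. On the other hand, the Cauchy--Schwarz inequality gives $(\sum_q|\cE_q|)^2\leq M\sum_q\nu(q)$. With \eqref{eq:many} and \eqref{eq:few}, this yields
$$
\frac{|\cE|^2H^2}{(\log X)^2}\ll\frac{H^2}{(\log X)^4}\big(|\cE|H+|\cE|^2\log X\big).
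$$
For large $X$ the second term on the right is absorbed by the left-hand side. Hence $|\cE|\ll H$, and Theorem C follows. \qed

\end{document}
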